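\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\cO{\mathcal O}
\def\cL{\mathcal L}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cX{\mathcal X}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\title[Irrational Seshadri constants on Enriques surfaces]{Quadruple points and irrational Seshadri constants on Enriques surfaces}
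\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Seshadri constant at a very general point of a very general Enriques surface equals $\sqrt{H^2}$ for all $H$ in an explicit open subset of the ample cone. As a consequence, these constants generate all real quadratic fields, and the Mori cone of the blow-up at one point has a circular boundary piece of full dimension. We also prove that the constant equals twice Cossec's invariant $\phi(H)$ exactly when $H^2\geq 4\phi(H)^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be an ample class on a smooth complex projective surface $S$, and let $E$ be the exceptional curve of the blow-up of $S$ at a point $x$. The \emph{Seshadri constant} $\varepsilon(H,x)$ is the largest real number $a$ for which $H-aE$ is nef. It is at most $\sqrt{H^2}$. When it is smaller, it is computed by a curve, and is therefore rational if $H$ is a line bundle. To prove the equality $\varepsilon(H,x)=\sqrt{H^2}$ one has to exclude infinitely many classes of singular curves, and for a long time no irrational Seshadri constant was known.

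On an Enriques surface the relevant invariant is Cossec's $\phi(H)$, the smallest degree of a half-fiber of an elliptic pencil. Szemberg \cite{Sz} proved that the global constant $\inf_x\varepsilon(H,x)$ is rational. Galati and Knutsen \cite[Thm.~1.3]{GK} proved that it equals $\phi(H)$ when $S$ is very general. This value is attained on the half-fibers, and their theorem leaves open the value at a very general\footnote{A pair $(S,x)$ is ``very general'' if it avoids countably many proper closed analytic subsets of the moduli space. In all our statements these subsets are independent of $H$.} point. There it gives the first of the inequalities
\begin{equation}\label{eq:bounds}
\phi(H)\leq\varepsilon(H,x)\leq\min\bigl\{2\phi(H),\sqrt{H^2}\bigr\},
\end{equation}
and the bound $2\phi(H)$ comes from the elliptic fiber through $x$.

Irrational Seshadri constants have very recently been found by Laface and Ugaglia \cite{LU} and by Malara, Merta, Szpond and Zieli\'nski \cite{MMSZ}, for particular line bundles on rational surfaces. Rollenske \cite{Ro} then found them on certain surfaces of Picard number one, including $K3$ surfaces of degree two. Our first main result treats a whole open subset of the ten-dimensional ample cone of an Enriques surface.

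\begin{thm}\label{main1}
Let $S$ be a very general Enriques surface and $x\in S$ a very general point. Let $F$ and $G$ be half-fibers with $n:=F\cdot G\in\{2,3\}$, and set $M:=\frac6nF+G$, so that $M^2=12$. Then $\varepsilon(H,x)=\sqrt{H^2}$ for every real ample class $H$ such that
\begin{equation}\label{eq:shell}
\frac{97}{28}\leq\frac{H\cdot M}{\sqrt{H^2}}\leq\frac72 .
\end{equation}
\end{thm}

The quotient in \eqref{eq:shell} takes all values $\geq\sqrt{12}$, and $\sqrt{12}<97/28$. Thus \eqref{eq:shell} defines a spherical shell around $M$ in the hyperbolic space of ample rays. For example, if $F\cdot G=2$, then $H=5F+2G$ has $H^2=40$ and $H\cdot M=22$. Its Seshadri constant at $x$ is $2\sqrt{10}$, whereas its global Seshadri constant is $4$.

\begin{corollary}\label{cor}
Let $(S,x)$ be very general and $X=\Bl_xS$.
\begin{itemize}
\item[(i)] Every real quadratic field equals $\QQ(\varepsilon(H,x))$ for some ample line bundle $H$ on $S$.
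\item[(ii)] There is a nonzero class $D\in N^1(X)_{\mathbb R}$ with $D^2=0$ and $K_X\cdot D>0$, in a neighborhood of which the nef cone and the Mori cone of $X$ both coincide with the closed positive cone.
\end{itemize}
\end{corollary}

Part (ii) is the behavior that the $(-1)$-curves conjecture predicts for very general blow-ups of the plane. There, Ciliberto, Miranda and Ro\'e \cite{CMR} have constructed quadric cones of positive codimension in the boundary of the Mori cone.

The second main result decides when the elliptic fiber computes the Seshadri constant, and improves the lower bound in \eqref{eq:bounds} in the remaining cases.

\begin{thm}\label{main2}
Let $(S,x)$ be very general and let $H$ be a real ample class. Then $\varepsilon(H,x)=2\phi(H)$ if and only if $H^2\geq4\phi(H)^2$. If $H^2<4\phi(H)^2$, then
\[
\varepsilon(H,x)\geq\frac{H^2+2\phi(H)^2}{3\phi(H)}\geq\frac{2\sqrt2}{3}\sqrt{H^2}.
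\]
\end{thm}

In particular, the value of $\varepsilon(H,x)$ is now known for all but finitely many types of polarizations with a given $\phi$. For every $H$ it is within $6\%$ of the upper bound in \eqref{eq:bounds}. The shells \eqref{eq:shell} fill only a small part of the region $H^2<4\phi(H)^2$, however, and we do not settle the following:

\begin{question}
Is $\varepsilon(H,x)=\min\{2\phi(H),\sqrt{H^2}\}$ for every ample $H$ when $(S,x)$ is very general?
\end{question}

To prove Theorem \ref{main1} we specialize $(S,x)$ so that $x$ becomes a quadruple point of an elliptic curve of class $M$. Such curves are constructed in \S\ref{sec:curves}, by unfolding an $A_4$-singularity. A curve violating the theorem has a leading term along this elliptic curve. The leading term is a divisor on an elliptic ruled surface with four prescribed singular points, and in \S\ref{sec:tate} we show that it cannot exist. Since the nef cone of $S$ is round, the whole ten-dimensional problem is thereby reduced to one inequality with one real parameter. Both theorems are proved in \S\ref{sec:ses}.

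The study of leading terms along an obstructed curve is due to Petrakiev \cite{Pe}. It underlies the reflection method of Dionne and Roth \cite[Thm.~8.1]{DR}, which is also used in \cite{LU}, and the first assertion of Theorem \ref{main2} is an application of that method. By itself it would give only the outer boundary of the shell. To reach the interior we keep track of the singularities forced by the exceptional curve, in the spirit of the ``throws'' of Ciliberto and Miranda \cite{CM}. The idea of using a Tate curve to gain a real parameter comes from OpenAI's proof of Nagata's conjecture \cite{OAI} (see also \cite{Te,Br}), and our estimate for Newton polygons is related to Ito's toric bounds \cite{It}.

\section{Background results}\label{sec:back}

\subsection{Enriques surfaces and their periods}
We refer to \cite{BHPV,CD,DK,Na} for the facts in this subsection. Let $\Lambda=U\oplus E_8(-1)$, with a fixed positive cone. A \emph{marking} of an Enriques surface $S$ is an isometry $\Num(S)\simeq\Lambda$ respecting the positive cones. The marked Enriques surfaces form a connected family of dimension $10$.

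A general $S$ is \emph{unnodal}, meaning that it has no $(-2)$-curves. Its nef cone is then the closed positive cone, and the classes of half-fibers are the primitive isotropic vectors in that cone. The group $O^+(\Lambda)$ permutes these vectors transitively. The function $\phi$ is defined on real ample classes by the same formula as on line bundles, and $\phi(H)^2\leq H^2$.

\begin{lemma}\label{lem:pairs}
For $n\in\{2,3\}$, the group $O^+(\Lambda)$ is transitive on pairs $(F,G)$ of primitive isotropic vectors in the closed positive cone with $F\cdot G=n$.
\end{lemma}

\begin{proof}
We may fix $F\in U$. Then $G$ is determined by its component $v\in E_8(-1)$, which satisfies $v^2\equiv0\pmod{2n}$. Eichler transvections change $v$ by arbitrary multiples of $n$, and $v$ is not divisible by $n$ because $G$ is primitive. Finally, the Weyl group of $E_8$ is transitive on the nonzero isotropic vectors of $E_8/2E_8$, and on those of $E_8/3E_8$.
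\end{proof}

The second cohomology of the $K3$ cover is $\Lambda\oplus\Lambda\oplus U$. The covering involution acts by $\sigma(a,b,u)=(b,a,-u)$, and the pull-back of $a\in\Lambda$ is $(a,a,0)$. Let $\Lambda^-$ be the anti-invariant sublattice. Every $\omega\in\Lambda^-\otimes\CC$ with $\omega^2=0$ and $\omega\cdot\bar\omega>0$ that is orthogonal to no $(-2)$-vector of $\Lambda^-$ is the period of an Enriques surface. The period map is a local isomorphism.

\subsection{Persistent classes}

\begin{defn}
A class $\gamma=L-\mu E$, with $L\in\Lambda$ and $\mu\in\ZZ$, is \emph{persistent} if it is the numerical class of an effective divisor on $\Bl_xS$ for every marked Enriques surface $S$ and every $x\in S$.
\end{defn}

By semicontinuity, the pairs $(S,x)$ on which a given class is effective form a closed analytic subset of the connected space of marked pairs. Hence every effective class on the blow-up of a very general pair is persistent. For such a pair we conclude that
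\begin{equation}\label{eq:crit}
\varepsilon(H,x)\geq a\quad\text{if}\quad H\cdot L\geq a\mu\ \text{ for all persistent classes }L-\mu E.
\end{equation}
The set of persistent classes is invariant under $O^+(\Lambda)$, so we are free to change markings.

Suppose that a family of blown-up Enriques surfaces over a disc is given. One of the two line bundles in a persistent class then has sections on all fibers. After shrinking the disc, the class is therefore cut out by an effective divisor on the total space containing no fiber.

\subsection{Flat limits}\label{ss:flat}
The following degeneration is needed only for the lower bound in Theorem \ref{main2}. Let $J$ be an elliptic curve with group law $\oplus$, and let $R=\Sym^2J$. Write $\mathfrak f$ for the class of a ruling and $\mathfrak s$ for the class of the sections $\{y_0+y\mid y\in J\}$.

Each nonzero $2$-torsion point $\eta$ defines a curve $\{y+(y\oplus\eta)\mid y\in J\}$ of class $2\mathfrak s-\mathfrak f$. Let $T$ and $T'$ be two of these three disjoint curves. Embed $T$ as a plane cubic. Let $P$ be the blow-up of $\PP^2$ at nine points $y_i\in T$, very general subject to $\sum y_i\in|N_{T/R}\otimes N_{T/\PP^2}|$.

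\begin{thm}[{\cite[Thm.~2.2]{CDGK}; see also \cite[Thm.~2.3]{GK}}]\label{thm:flat}
There is a flat family $\mathfrak X$ over a disc, with smooth total space, whose central fiber is $R\cup_TP$ and whose other fibers $\mathfrak X_t$ are Enriques surfaces. Line bundles on $R\cup_TP$ extend to $\mathfrak X$. The resulting map $\Pic(R\cup_TP)\to\Pic\mathfrak X_t$ is surjective, with kernel generated by $(T,-T)$.
\end{thm}

\section{Elliptic curves with a quadruple point}\label{sec:curves}

Fix $n\in\{2,3\}$ and a class $M\in\Lambda$ as in Theorem \ref{main1}. The goal of this section is the following:

\begin{prop}\label{prop:family}
There exist a smooth pointed algebraic curve $(B,0)$, a family $(S_\tau,x_\tau)_{\tau\in B}$ of pointed marked unnodal Enriques surfaces, and a flat family of curves $\Gamma_\tau\subset X_\tau:=\Bl_{x_\tau}S_\tau$ of class $M-4E$, with the following properties.
\begin{itemize}
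\item[(i)] The total space of the family of curves is smooth, and $\Gamma_\tau$ is a smooth elliptic curve for $\tau\neq0$. The curve $\Gamma_0$ consists of two smooth rational $(-4)$-curves $\Gamma',\Gamma''$ meeting transversally in two points.
\item[(ii)] The curve $\Gamma_\tau$ meets $E$ transversally in four points $p_1,\dots,p_4$, which form sections over $B$. For $\tau=0$ we have $p_1,p_2\in\Gamma'$ and $p_3,p_4\in\Gamma''$.
\item[(iii)] The map $H^1(T_{X_\tau})\to H^1(N_{\Gamma_\tau/X_\tau})$ is surjective for all $\tau$.
\end{itemize}
\end{prop}

The curve $\Gamma_0$ will come from two nodal half-fibers sharing their node. We find these by deforming a surface with six $(-2)$-curves.

\begin{lemma}\label{lem:six}
There is an Enriques surface $S_*$, with period $\omega_*$, carrying a half-fiber $F$ and $(-2)$-curves $r_1,\dots,r_6$ such that the following hold.
\begin{itemize}
\item[(i)] The seven classes form a basis of a primitive sublattice of $\Num(S_*)$. Their nonzero mutual intersection numbers are
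\begin{gather*}
r_1\cdot r_2=r_2\cdot r_3=r_3\cdot r_4=1,\qquad r_5\cdot r_1=r_6\cdot r_2=r_5\cdot r_6=2,\\
F\cdot r_5=1,\qquad F\cdot r_6=n-1.
\end{gather*}
\item[(ii)] The components $r_i^\pm$ of the preimage of $r_i$ on the $K3$ cover can be labelled so that the classes $\delta_i=r_i^+-r_i^-$ are a standard basis of $\Lambda^-\cap\omega_*^\perp\simeq(A_4\oplus A_1\oplus A_1)(-2)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The lattice.} Consider the abstract lattice described in (i). It splits off the hyperbolic plane $\langle F,r_5\rangle$. The complement is isomorphic to $F^\perp/F$, which has the basis $r_1,\dots,r_4$ and $y=(n-1)r_5-r_6$. We have
\[
y^2=-2n^2,\qquad y\cdot r_1=2(n-1),\qquad y\cdot r_2=-2,\qquad y\cdot r_3=y\cdot r_4=0.
\]
The projection of $y$ to the span of $r_1,\dots,r_4$ has square $-16/5$ if $n=2$ and $-8$ if $n=3$. So the complement is negative definite. Its Gram matrix has a $3\times3$ minor equal to $\pm1$, so its discriminant group is generated by two elements. By \cite[Cor.~1.12.3]{Ni} our lattice embeds primitively in $\Lambda$. We take $F$ in the closed positive cone.

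\emph{The period.} Choose a primitive sublattice $\bar R\simeq(A_4\oplus A_1\oplus A_1)(-1)$ of $\Lambda$, with simple roots $\bar r_1,\dots,\bar r_6$. The $r_i$ and the $\bar r_i$ are bases of isometric subspaces of the quadratic space $\Lambda/2\Lambda$. By Witt's theorem and the surjectivity of $O(\Lambda)\to O(\Lambda/2\Lambda)$, we may assume that $\bar r_i\equiv r_i\pmod2$.

Set $\delta_i=(\bar r_i,-\bar r_i,0)$, and let $\omega_*$ be very general among the periods orthogonal to all $\delta_i$. Then the $\delta_i$ are a basis of $\Lambda^-\cap\omega_*^\perp$, a lattice without $(-2)$-vectors. So $\omega_*$ is the period of an Enriques surface $S_*$. The Picard lattice of its cover is $\{(a,b,0)\mid a-b\in\bar R\}$.

Let $\Delta\subset\Lambda$ be the set of roots congruent modulo $2$ to a root of $\bar R$. If $r\in\Delta$ is congruent to $\bar r$, then
\[
r^\pm=\tfrac12(r\pm\bar r,\,r\mp\bar r,\,0)
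\]
are orthogonal algebraic $(-2)$-classes. Hence $r$ or $-r$ is effective. Conversely, if $(a,b,0)$ is a component of the preimage of a $(-2)$-curve, then $(a-b)^2=-2$, so the curve $a+b$ belongs to $\Delta$. The nef cone of $S_*$ is thus a chamber of $\Delta$.

The product of the reflections in $r^+$ and $r^-$ commutes with $\sigma$, fixes $\omega_*$, and induces the reflection in $r$ on $\Lambda$. By changing the marking we can therefore make any chamber the nef cone.

\emph{The chamber.} Call a root \emph{vertical} if it is orthogonal to $F$. Two roots of $E_8$ that are congruent modulo $2$ agree up to sign. So the vertical roots congruent to a vertical root $r$ are the vectors $\pm r+2jF$, $j\in\ZZ$.

It follows that the vertical roots of $\Delta$ form an affine system of type $\widetilde A_4$, together with at most one system of type $\widetilde A_1$ orthogonal to it. The first has simple roots $r_1,\dots,r_4$ and $r_0=2F-r_1-\dots-r_4$. The second consists of roots congruent to $r_6$ and can occur only for $n=3$.

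In the second system, choose $\beta_0$ with $r_5\cdot\beta_0=0$ and $r_6\cdot\beta_0\geq0$, and take $\beta_0$ and $\beta_1=2F-\beta_0$ as simple roots. The even number $r_6\cdot\beta_0=-y\cdot\beta_0$ is less than $6$ by the Cauchy--Schwarz inequality, which is strict because $y\cdot r_2\neq0=\beta_0\cdot r_2$. Hence $r_6\cdot\beta_1\geq0$.

We choose the chamber so that $F$ is nef and the vertical $(-2)$-curves are the simple roots just listed. Then $r_5$ and $r_6$ are effective, and they meet every curve contained in a fiber of $|2F|$ nonnegatively.

\emph{Irreducibility of $r_5$ and $r_6$.} Let $r\in\{r_5,r_6\}$. Suppose first that $r\equiv C+V$, where $C$ is an irreducible curve and $V\geq0$ is contained in fibers. Then
\[
-2\leq C^2=-2-2r\cdot V+V^2
\]
forces $r\cdot V=V^2=0$, and hence $V=0$. This settles the case $r\cdot F=1$.

There remains $r=r_6$ with $n=3$. It has a component $C$ with $r_6\cdot C<0$, which is a non-vertical $(-2)$-curve. By the above we only need to exclude $C\cdot F=1$. In that case $C\equiv r_5\pmod2$, so $r_6\cdot C$ is even and $y'=2C-r_6\in F^\perp$ is congruent to $y$ modulo $4$. From $y'^2=-10-4r_6\cdot C\leq0$ we get $y'^2=-2$. As $y'\cdot r_2\equiv2\pmod4$, we must have $y'=\pm r_2$ modulo $F$. Then $y'\cdot r_1$ is odd, contradicting $y\cdot r_1=4$.
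\end{proof}

By part (ii) of the lemma, the chain $r_1,\dots,r_4$ lifts to two disjoint chains $r_i^+$ and $r_i^-$, and
\[
r_5^+\cdot r_1^\pm=r_6^+\cdot r_2^\pm=r_5^+\cdot r_6^\pm=1.
\]
Therefore $r_5$ meets the chain transversally in two points of $r_1\setminus r_2$, and $r_6$ meets it transversally in two points of $r_2\setminus(r_1\cup r_3)$. Moreover $r_5$ and $r_6$ meet transversally in two points off the chain. Set
\[
\rho=r_1+2r_2+r_3,\qquad F'=r_5+r_1,\qquad F''=r_6+2\rho+r_4.
\]
Then $F'^2=F''^2=0$, $F'\cdot F''=6$ and $(F'+F'')\cdot F=n$. The class $F'+F''-\frac6nF$ is isotropic, and it is primitive by part (i). By Lemma \ref{lem:pairs} we can mark $S_*$ so that $M=F'+F''$.

\begin{lemma}\label{lem:nodes}
There are an unnodal marked Enriques surface $S$ and a point $x\in S$ with the following property. The blow-up $X=\Bl_xS$ contains smooth rational curves $\Gamma'$ and $\Gamma''$, of classes $F'-2E$ and $F''-2E$, such that $\Gamma'+\Gamma''+E$ has normal crossings. Moreover, the map
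\begin{equation}\label{eq:KS}
H^1(T_X)\longrightarrow H^1(N_{\Gamma'/X})\oplus H^1(N_{\Gamma''/X})
\end{equation}
is surjective.
\end{lemma}

\begin{proof}
Let $\cD$ be the Kuranishi space of $S_*$, which we shrink as needed. The functions $d_i(t)=\omega_t\cdot\delta_i$, $1\leq i\leq6$, are part of a coordinate system on $\cD$.

The chain $r_1,\dots,r_4$ contracts in the family \cite{Ar,BW}. Near the resulting singular point $o$, the contracted family has an equation
\begin{equation}\label{eq:A4}
vw=\prod_{i=1}^5(z-\zeta_i(t)),
\end{equation}
and $r_i+\dots+r_{j-1}$ deforms as an exceptional cycle precisely over $\zeta_i=\zeta_j$. Thus $\zeta_i-\zeta_j$ is a unit times $d_i+\dots+d_{j-1}$. On $S_*$ the functions $v$ and $z$ vanish to orders $i$ and $1$ along $r_i$.

\emph{Four branches.} On the $K3$ cover of $S_*$ consider the divisors
\[
R'=r_5^++r_1^-,\qquad R''=r_6^++\rho^++\rho^-+r_4^-,
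\]
whose images are $F'$ and $F''$. Both have square $-2$. Both have $h^0=1$, as one sees by removing, one at a time, components that meet the divisor negatively. Hence $h^1=0$.

Since $R'-\sigma R'=\delta_5-\delta_1$ and $R''-\sigma R''=\delta_6-\delta_4$, the two divisors extend, uniquely, over the smooth $8$-dimensional space
\[
\cD'=\{d_5=d_1,\ d_6=d_4\}.
\]
The differences $\zeta_i-\zeta_{i+1}$ are still part of a coordinate system on $\cD'$.

Identify a neighborhood of the chain $r_i^+$ with a neighborhood of the chain $r_i$. There, $R',\sigma R',R'',\sigma R''$ restrict to
\[
C_1,\qquad C_2+r_1,\qquad C_3+\rho,\qquad C_4+\rho+r_4,
\]
where $C_1,C_2$ are the two germs of $r_5$ and $C_3,C_4$ are the two germs of $r_6$. Using $\rho^2=-4$, $\rho\cdot r_1=0$ and $\rho\cdot r_4=1$, one finds that
\begin{equation}\label{eq:local}
\text{any two of these four divisors have local intersection number }1.
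\end{equation}
This property persists over $\cD'$.

Replace $z$ by $z+cv$ for a general constant $c$, and adjust $w$ so that \eqref{eq:A4} still holds. Then $z$ is a parameter on each $C_j$, and
\[
v=\lambda_jz+\cdots\ \text{ on }C_1,C_2,\qquad v=\lambda_jz^2+\cdots\ \text{ on }C_3,C_4.
\]
Here all $\lambda_j$ are nonzero, $\lambda_1\neq\lambda_2$ and $\lambda_3\neq\lambda_4$.

Consider the image in \eqref{eq:A4} of the $j$th family of divisors over $\cD'$. It is a hypersurface, because the contraction is small. It is finite over the space with coordinates $(z,t)$, and of degree one, as one sees over the points $(z,0)$ with $z\neq0$. It is therefore a graph $v=V_j(z,t)$, $w=W_j(z,t)$.

Put $z_i=z-\zeta_i$. The five functions $z_i$ are part of a coordinate system on $\CC\times\cD'$. By unique factorization,
\[
V_j=U_j\prod_{i\in I_j}z_i,\qquad W_j=U_j^{-1}\prod_{i\notin I_j}z_i,
\]
where $U_j(0)=\lambda_j$, $|I_1|=|I_2|=1$ and $|I_3|=|I_4|=2$.

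Suppose that $I_j\subset I_k$ for some $j\neq k$. Up to units, we then have $V_j-V_k=\prod_{i\in I_j}z_i$ and $W_j-W_k=\prod_{i\notin I_k}z_i$. So the two graphs are disjoint when the $\zeta_i$ are distinct, contradicting \eqref{eq:local}. After renumbering the $\zeta_i$ we therefore have
\[
I_1=\{1\},\qquad I_2=\{2\},\qquad I_3=\{3,4\},\qquad I_4=\{3,5\}.
\]

\emph{Making the branches concurrent.} The equations
\[
U_1z_1=U_2z_2=U_3z_3z_4,\qquad U_3z_4=U_4z_5
\]
have independent differentials at the origin. They define a smooth $6$-dimensional germ $Z\subset\CC\times\cD'$, on which $z_3,z_4$ are part of a coordinate system. At a general point $(z,t)\in Z$ the $z_i$ are nonzero and pairwise distinct, since $\lambda_1\neq\lambda_2$ and $\lambda_3\neq\lambda_4$.

Let $S$ be the surface corresponding to $t$. The four graphs pass through a common point $x\in S$, and by \eqref{eq:local} they are pairwise transversal there and meet nowhere else. Near $(S,x)$, the scheme of pointed surfaces over $\cD'$ whose marked point lies on all four graphs is isomorphic to $Z$.

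On the contracted $K3$ covers, the images of $R'$ and $R''$ form smooth families of rational curves. Hence they give two rational curves on $S$, of classes $F'$ and $F''$, each having a node at $x$ as its only singularity. These curves meet transversally in two further points, near $r_5\cap r_6$. Let $\Gamma'$ and $\Gamma''$ be their strict transforms.

\emph{The surface $S$ is unnodal.} A $(-2)$-curve would give a $(-4)$-vector of $\Lambda^-$ orthogonal to $\omega_t$. The hyperplanes defined by such vectors are locally finite, so this vector would be orthogonal to $\omega_*$. By Lemma \ref{lem:six}(ii) and the equations of $\cD'$, two of the $\zeta_i(t)$ would then coincide. This is not the case.

\emph{Surjectivity.} The source of \eqref{eq:KS} is the $12$-dimensional space of first order deformations of $(S,x)$. The target has dimension $6$. Along a deformation in the kernel, both $\Gamma'$ and $\Gamma''$ deform. Then $R'$ and $R''$ deform on the cover, so the deformation of $S$ is tangent to $\cD'$. These two curves are rigid, so they deform inside the families constructed above, and the marked point stays on all four graphs. The kernel is thus contained in the tangent space to $Z$, and has dimension at most $6$.
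\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:family}]
Let $\Gamma_0=\Gamma'+\Gamma''$. Its normal bundle $N$ has degree $-2$ on each component, so $h^0(N)=0$ and $h^1(N)=4$. The sheaf $N_{\Gamma'/X}\oplus N_{\Gamma''/X}$ is a subsheaf of $N$ with quotient supported at the two nodes. Hence $H^1(T_X)\to H^1(N)$ is surjective, by Lemma \ref{lem:nodes}.

Take an algebraic versal family of $(S,x)$, with smooth base of dimension $12$. At $\Gamma_0$, the relative Hilbert scheme of the blown-up family has an $8$-dimensional tangent space, and it has dimension at least $12+\chi(N)=8$. So it is smooth there.

The tangent vectors preserving both nodes lie in the $6$-dimensional kernel of \eqref{eq:KS}. Therefore the two nodes can be smoothed independently. Let $B$ be a smooth curve through $\Gamma_0$ that smooths both to first order. Properties (i) and (ii) hold after shrinking $B$ and making an \'etale base change. Property (iii) and unnodality are open conditions.
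\end{proof}

\section{Singular divisors on elliptic ruled surfaces}\label{sec:tate}

Let $N$ be a line bundle on a smooth curve $\Gamma$. A class $e\in H^1(N)$ defines an extension
\[
0\longrightarrow\cO_\Gamma\stackrel{t}{\longrightarrow}V_e\longrightarrow N^{-1}\longrightarrow0 .
\]
Near a point $p$, complete $t$ to a frame $t,u$ of $V_e$. Let $\cL$ be a line bundle. For a section $s=\sum_js_ju^{k-j}t^j$ of $\Sym^kV_e\otimes\cL$ and an integer $m\geq1$, set
\[
\nu_{p,m}(s)=\min_j\,(\ord_ps_j+mj).
\]
This does not depend on the choice of $u$.

Throughout this section we fix a rational number $\theta$ with $0<\theta<\frac18$, and we put
\[
\kappa_1=8\theta,\qquad\kappa_2=8\theta(1-\theta),\qquad l_1(i,j)=i+\kappa_1j,\qquad l_2(i,j)=i+\kappa_2j .
\]
Note that $0<\kappa_2<\kappa_1<1$.

\begin{lemma}\label{lem:newton}
Let $f\in\CC[y^{\pm1},z]$ be nonzero, of degree at most $k$ in $z$, with support $Q\subset\ZZ^2$. Let $y_1\neq y_2$ be nonzero complex numbers. Assume that for $c=1,2$ the expansion of $f$ at $(y_c,1)$ contains only monomials $(y-y_c)^i(z-1)^j$ with $i+4j\geq\nu$. Then
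\[
\max_Ql_1-\min_Ql_2\geq2\theta\nu,\qquad\max_Ql_2-\min_Ql_1\geq2\theta\nu-8\theta^2k.
\]
\end{lemma}

\begin{proof}
Write $f=(z-1)^rh$ with $h(y,1)\neq0$. Let $i_-\leq i_+$ be the extreme exponents of $y$ in $f$. The Laurent polynomial $h(y,1)$ vanishes to order at least $\nu-4r$ at both $y_1$ and $y_2$, so
\[
i_+-i_-+8r\geq2\nu .
\]
The coefficients of $y^{i_+}$ and $y^{i_-}$ in $f$ are divisible by $(z-1)^r$. Hence $Q$ contains a point $(i_+,j_+)$ with $j_+\geq r$, and points $(i_-,j)$ and $(i_-,j')$ with $j'\geq j+r$. We obtain
\begin{align*}
\max_Ql_1&\geq\theta\,l_1(i_+,j_+)+(1-\theta)\,l_1(i_-,j')\\
&\geq l_2(i_-,j)+\theta(i_+-i_-+8r)\ \geq\ \min_Ql_2+2\theta\nu .
\end{align*}
The second inequality is the first one applied to $z^kf(y^{-1},z^{-1})$, since $\kappa_1-\kappa_2=8\theta^2$.
\end{proof}

We return to the family of Proposition \ref{prop:family}, and write $N_\tau=N_{\Gamma_\tau/X_\tau}$.

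\begin{prop}\label{prop:tate}
Fix integers $k\geq0$, $\delta$ and $\nu$. Let $\tau\in B$ and $e\in H^1(N_\tau)$ be general. Suppose that there are a line bundle $\cL$ of degree $\delta$ on $\Gamma_\tau$ and a nonzero section $s$ of $\Sym^kV_e\otimes\cL$ with $\nu_{p_i,4}(s)\geq\nu$ for $i=1,\dots,4$. Then
\begin{equation}\label{eq:key}
\delta+2k\geq4\theta\nu-8\theta^2k .
\end{equation}
\end{prop}

\begin{proof}
The pairs $(\tau,e)$ with $\tau\neq0$ form a vector bundle over $B\setminus\{0\}$. The existence of $(\cL,s)$ is a Zariski closed condition on them, by semicontinuity and the properness of $\Pic^\delta$. It therefore suffices to exhibit one point of this bundle, with values in some algebraically closed field, at which the existence of $(\cL,s)$ implies \eqref{eq:key}.

Let $\tau$ now denote a local parameter of $B$ at $0$. Let $K$ be the completed algebraic closure of $\CC(\!(\tau)\!)$, with $\val\tau=1$.

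\emph{The curve.} By Proposition \ref{prop:family}(i), our curve becomes over $K$ a Tate curve $K^*/q^\ZZ$ with $\val q=2$ (see \cite[Ch.~V]{Si}). Take $p_1$ as origin. By Proposition \ref{prop:family}(ii), the points $p_1,p_2$ have representatives of valuation $0$ with distinct leading coefficients. Likewise $p_3,p_4$ have representatives of valuation $1$ with distinct leading coefficients.

The line bundle $N^{-1}(-p_1-\dots-p_4)$ has degree zero on both components of $\Gamma_0$. Thus $N^{-1}$ is represented by four points of $K^*$ whose product has even valuation. Choose $a_1,b_1,a_2,b_2\in K^*$ with
\[
\val a_1=\tfrac{1-\kappa_1}2,\qquad\val b_1=\tfrac{1+\kappa_1}2,\qquad\val a_2=\tfrac{3-\kappa_2}2,\qquad\val b_2=\tfrac{3+\kappa_2}2 .
\]
These valuations add up to $4$. After multiplying one of the points by a unit, we may therefore assume that the divisor $[a_1]+[a_2]+[b_1]+[b_2]$ represents $N^{-1}$.

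\emph{The extension.} Let
\[
\Theta(y)=\prod_{i\geq0}(1-q^iy)\prod_{i\geq1}(1-q^i/y),
\]
so that $\Theta(qy)=-y^{-1}\Theta(y)$. Put $\vartheta_a(y)=\Theta(y/a_1)\Theta(y/a_2)$ and $\vartheta_b(y)=\Theta(y/b_1)\Theta(y/b_2)$. The section $t=(\vartheta_a,-\vartheta_b)$ of
\[
V=\cO([a_1]+[a_2])\oplus\cO([b_1]+[b_2])
\]
vanishes nowhere, and $\det V\simeq N^{-1}$. Hence $V=V_e$ for some $e$. This is the point we use.

A section $s$ of $\Sym^kV\otimes\cL$ has $k+1$ components, each a theta function of degree $d:=\delta+2k$. Dehomogenize by taking the ratio $z$ of the generators of the first and second summands. Then $s$ becomes a series
\[
s(y,z)=\sum_{i\in\ZZ}\sum_{j=0}^kc_{ij}y^iz^j,
\]
convergent for all $y\in K^*$, such that
\begin{equation}\label{eq:period}
s(qy,\lambda z)=c\,y^{-d}s(y,z),\qquad\lambda=\frac{b_1b_2}{a_1a_2},
\end{equation}
for some $c\in K^*$. The curve $t=0$ is the graph of $g=\vartheta_b/\vartheta_a$. Consequently $\nu_{p_i,4}(s)$ is the order of $s(y,z)$ when $y-p_i$ has weight $1$ and $z-g(y)$ has weight $4$.

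\emph{Two initial forms.} For $P=(P',P'')\in\QQ^2$, let $Q(P)$ be the finite set of $(i,j)$ at which $\val c_{ij}+iP'+jP''$ is minimal. Consider the three points
\[
P_0=(0,-\kappa_1-\kappa_2),\qquad P_1=(1,-\kappa_2),\qquad P_2=(2,0),
\]
and write $Q_h=Q(P_h)$.

For $0\leq\val y\leq2$ and $0<\val a<2$, all factors of $\Theta(y/a)$ other than $1-y/a$ reduce to $1$. It follows that $\lambda g$ reduces to the constant $1$ on the circle $\val y=0$. Similarly $(b_2/a_2)g$ reduces to $1$ on the circle $\val y=1$.

Scale the series $s(y,z/\lambda)$ so that its reduction is a nonzero Laurent polynomial. This polynomial has support $Q_0$. The vanishing conditions at $p_1$ and $p_2$ pass to the reduction, and say that it satisfies the hypothesis of Lemma \ref{lem:newton}. In the same way, $s(\tau y,a_2z/b_2)$ and the points $p_3,p_4$ give a polynomial with support $Q_1$ satisfying that hypothesis. Hence
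\begin{equation}\label{eq:two}
\max_{Q_0}l_2-\min_{Q_0}l_1\geq2\theta\nu-8\theta^2k,\qquad\max_{Q_1}l_1-\min_{Q_1}l_2\geq2\theta\nu .
\end{equation}

\emph{Going around the curve.} Let $\mathbf v\in Q(P)$ and $\tilde{\mathbf v}\in Q(\tilde P)$. Adding the two inequalities that express minimality gives $\langle\mathbf v-\tilde{\mathbf v},\tilde P-P\rangle\geq0$. Now $P_1-P_0=(1,\kappa_1)$ and $P_2-P_1=(1,\kappa_2)$. Moreover $Q_2=Q_0-(d,0)$ by \eqref{eq:period}, since $P_2-P_0=(\val q,\val\lambda)$. Therefore
\[
\min_{Q_0}l_1\geq\max_{Q_1}l_1,\qquad\min_{Q_1}l_2\geq\max_{Q_0}l_2-d .
\]
Adding these two inequalities and the two in \eqref{eq:two} gives $d\geq4\theta\nu-8\theta^2k$.
\end{proof}

\begin{remark}
For $\theta=\nu/4k$, inequality \eqref{eq:key} reads $k(\delta+2k)\geq\nu^2/2$. To leading order, the two sides are the number of sections and the number of conditions, so the estimate is asymptotically sharp. The restriction $\theta<\frac18$ keeps the points $a_i,b_i$ away from the two circles containing the $p_i$. It is the origin of the constant $97/28$ in \eqref{eq:shell}.
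\end{remark}

\section{Seshadri constants on Enriques surfaces}\label{sec:ses}

We first describe the leading term of a persistent class along a curve.

\begin{lemma}\label{lem:limit}
Let $X=\Bl_xS$, with $S$ a marked Enriques surface. Let $\Gamma\subset X$ be a smooth irreducible curve meeting $E$ transversally in $m\geq1$ points $p_1,\dots,p_m$. Let $e$ lie in the image of $H^1(T_X)\to H^1(N_{\Gamma/X})$, and let $\gamma=L-\mu E$ be persistent.

Then there are an integer $k\geq0$, a line bundle $\cL$ of degree $\gamma\cdot\Gamma$ on $\Gamma$, and a nonzero section $s$ of $\Sym^kV_e\otimes\cL$ such that $\gamma-k\Gamma$ is effective on $X$ and
\[
\nu_{p_h,m}(s)\geq mk-\mu\qquad\text{for }h=1,\dots,m .
\]
\end{lemma}

\begin{proof}
Deformations of $(S,x)$ are unobstructed. So there is a family $\cX$ of blow-ups over a disc with coordinate $t$, with central fiber $X$, in which the conormal bundle of $\Gamma$ is $V_e$, with distinguished section $t$. Let $\mathcal E\subset\cX$ be the exceptional divisor.

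Let $\cC\subset\cX$ be an effective divisor of class $\gamma$ not containing $X$, and let $k$ be its multiplicity along $\Gamma$. Then $\cC|_X-k\Gamma$ is effective. The leading term of the equation of $\cC$ along $\Gamma$ is a nonzero section $s$ of $\Sym^kV_e\otimes\cO(\cC)|_\Gamma$.

Consider the ideals
\[
\mathcal J_\nu=\sum_{i+mj\geq\nu}\cO_\cX(-i\mathcal E-jX)\qquad(i,j\geq0).
\]
They satisfy $\mathcal J_\nu/\mathcal J_{\nu+1}=\bigoplus_{i+mj=\nu}\cO_E(i)$. Let $\nu$ be maximal such that the equation of $\cC$ lies in $\mathcal J_\nu\otimes\cO(\cC)$. Its class modulo $\mathcal J_{\nu+1}$ has a nonzero component $f\in H^0(\cO_E(\mu+i_0))$, for some $(i_0,j_0)$ with $i_0+mj_0=\nu$.

Near $p_h$ choose coordinates $(y,u,t)$ with $\mathcal E=\{y=0\}$ and $\Gamma=\{u=t=0\}$. Every monomial $y^iu^lt^j$ in the equation of $\cC$ satisfies $i+mj\geq\nu$ and $l+j\geq k$. The first inequality gives $\nu_{p_h,m}(s)\geq\nu$.

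The second shows that $f$, which is the coefficient of $y^{i_0}t^{j_0}$, vanishes to order at least $k-j_0$ at each of the $m$ points. Hence $\mu+i_0\geq m(k-j_0)$, that is, $\nu\geq mk-\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Put $a=\sqrt{H^2}$. As $y$ runs through $[\frac72,4]$, the function $\frac12(y+12/y)$ increases from $\frac{97}{28}$ to $\frac72$. So
\[
\frac{H\cdot M}{a}=\frac12\Bigl(y+\frac{12}y\Bigr),\qquad y=4(1-\theta),
\]
for a unique $\theta\in[0,\frac18]$. Since nefness is a closed condition, we may assume that $\theta$ is rational and $0<\theta<\frac18$.

Set $c=a/y$ and $\xi=H-cM$. Then
\[
\xi^2=0,\qquad\xi\cdot M=\frac c2(y^2-12)=c\,(2-16\theta+8\theta^2)>0 .
\]
Hence $\xi$ is nef on every unnodal marked Enriques surface.

Let $\gamma=L-\mu E$ be persistent, and put $\delta=L\cdot M-4\mu$. Take $(\tau,e)$ so general that Proposition \ref{prop:tate} applies to each of the finitely many triples $(k,\delta,4k-\mu)$ with $0\leq12k\leq L\cdot M$. By Proposition \ref{prop:family}(iii), we can apply Lemma \ref{lem:limit} to $\Gamma_\tau\subset X_\tau$ and $e$.

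We obtain an integer $k$ such that $\gamma-k\Gamma_\tau$ is effective. Intersecting with the nef classes $M$ and $\xi$ gives $12k\leq L\cdot M$ and $\xi\cdot L\geq k\,\xi\cdot M$. In particular \eqref{eq:key} holds with $\nu=4k-\mu$. Therefore
\begin{align*}
H\cdot L-a\mu&=\xi\cdot L+c(\delta+4\mu)-4c(1-\theta)\mu\\
&\geq c\,\bigl(k(2-16\theta+8\theta^2)+\delta+4\theta\mu\bigr)\\
&=c\,\bigl(\delta+2k+8\theta^2k-4\theta(4k-\mu)\bigr)\ \geq\ 0 .
\end{align*}
By \eqref{eq:crit} we have $\varepsilon(H,x)\geq\sqrt{H^2}$, and the opposite inequality always holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\Omega$ be the nonempty open cone on which both inequalities in \eqref{eq:shell} are strict.

(i) Let $d>1$ be a squarefree integer. The smooth quadric $H^2=d$ in $\Lambda\otimes\QQ$ has a rational point, because $\Lambda$ contains $U$. Its rational points are therefore dense among its real points, and one of them lies in $\Omega$. A positive multiple of it is the class of an ample line bundle whose Seshadri constant at $x$ is a positive rational multiple of $\sqrt d$.

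(ii) Take $D=H_0-\sqrt{H_0^2}\,E$ with $H_0\in\Omega$. Then $D^2=0$ and $K_X\cdot D=\sqrt{H_0^2}>0$. A class near $D$ has the form $H-aE$ with $H\in\Omega$ and $a>0$. If $a\leq\sqrt{H^2}$, it is nef. If $a>\sqrt{H^2}$, it meets the nef class $H-\sqrt{H^2}\,E$ negatively, so it lies outside the Mori cone.
\end{proof}

For Theorem \ref{main2} we need one more family of nef classes.

\begin{prop}\label{prop:horo}
Let $(S,x)$ be very general. If $H$ is a real ample class and $F$ is a half-fiber with $H\cdot F=\sqrt{H^2}$, then $\varepsilon(H,x)=\sqrt{H^2}$.
\end{prop}

\begin{proof}
We use the degeneration of \S\ref{ss:flat}. The Cartier divisor $(T',0)$ on $R\cup_TP$ defines an isotropic class on $\mathfrak X_t$. This class is primitive. Indeed, it has intersection number $1$ with the Cartier divisor formed by a section of class $\mathfrak s$ through $y_1$ and the exceptional curve over $y_1$.

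The negative of this class is not effective. Otherwise its limit would give effective divisors of classes $(j-1)T$ on $R$ and $-jT$ on $P$ for some integer $j$, which is absurd. So we can mark $\mathfrak X_t$ in such a way that $(T',0)$ corresponds to $F$.

Put $a=H\cdot F$, and represent $H$ by a real class $(H_R,H_P)$. Adding a real multiple of $(T,-T)$, we arrange that $H_R=\frac a2\mathfrak f$, which is nef. Then $H_P\cdot T=a$ and $H_P^2=a^2$.

Let $Y$ be the blow-up of $P$ at a very general point $y_{10}\in T$. Let $\widetilde T\in|-K_Y|$ be the strict transform of $T$, and put $D=H_P-aE$. We have $D^2=D\cdot\widetilde T=0$. Also $D$ has positive degree on the nef class pulled back from $T\subset P$. So $D$ lies in the closed positive cone.

By adjunction, a negative curve on $Y$ other than $\widetilde T$ is a $(-1)$-curve, or a $(-2)$-curve disjoint from $\widetilde T$. The class of such a $(-2)$-curve would restrict trivially to $\widetilde T$. By the generality of $y_1,\dots,y_{10}$ it would then be a multiple of the pull-back of $K_P$, which has square zero. So there are no such curves.

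If $C$ is a $(-1)$-curve, then $C+\widetilde T$ is effective of square zero. Hence $D\cdot C=D\cdot(C+\widetilde T)\geq0$. Thus $D$ is nef. By semicontinuity, $H_P-aE$ is also nef on the blow-up $P'$ of $P$ at a very general point.

Blow up $\mathfrak X$ along a section through that point. A persistent class $L-\mu E$ is cut out on the general fiber by an effective divisor $\cC$ containing neither $R$ nor $P'$. Therefore
\[
H\cdot L-a\mu=H_R\cdot\cC|_R+(H_P-aE)\cdot\cC|_{P'}\geq0,
\]
and we conclude by \eqref{eq:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We first show that for any half-fiber class $F$ and any ample class $H$,
\begin{equation}\label{eq:cusp}
H^2\geq4(H\cdot F)^2\quad\Longrightarrow\quad\varepsilon(H,x)\geq2H\cdot F .
\end{equation}

Take an unnodal surface on which $F$ is a smooth elliptic curve (see, e.g., \cite[Prop.~3.2]{GK}). Blow up a point of $F$, and let $\Gamma$ be the strict transform of $F$. The curve $F$ has no nonzero normal vector field. Moving the point transversally to $F$ therefore gives a nonzero class $e\in H^1(N_\Gamma)$. The bundle $V_e$ is then stable of degree $1$, so $\Sym^kV_e$ is semistable of slope $k/2$.

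Let $L-\mu E$ be persistent, and apply Lemma \ref{lem:limit} with $m=1$. The existence of the section $s$ gives
\[
L\cdot F-\mu+\tfrac k2\geq0 .
\]
Put $b=H\cdot F$. The class $\xi=H-2bF$ has $\xi^2\geq0$ and $\xi\cdot F=b>0$, so it is nef. Hence $\xi\cdot L\geq kb$, and
\[
H\cdot L\geq kb+2b\,L\cdot F\geq2b\mu .
\]
This proves \eqref{eq:cusp}.

Now let $F$ compute $\phi=\phi(H)$. By \eqref{eq:cusp} and \eqref{eq:bounds}, we have $\varepsilon(H,x)=2\phi$ if and only if $H^2\geq4\phi^2$.

Assume finally that $\phi^2\leq H^2<4\phi^2$. On the line $H+\mathbb RF$ there are ample classes $H_1$ and $H_2$ with $H_1^2=\phi^2$ and $H_2^2=4\phi^2$. We have
\[
H=(1-w)H_1+wH_2,\qquad w=\frac{H^2-\phi^2}{3\phi^2}\in[0,1).
\]
The class $H_1-\phi E$ is nef by Proposition \ref{prop:horo}, and $H_2-2\phi E$ is nef by \eqref{eq:cusp}. Hence
\[
\varepsilon(H,x)\geq(1+w)\phi=\frac{H^2+2\phi^2}{3\phi}\geq\frac{2\sqrt2}{3}\sqrt{H^2}.\qedhere
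\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra \textbf{29} (1974), 330--348.

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters, A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{Br} J.~Bruce, \emph{A tropical viewpoint on the Nagata--Biran--Szemberg conjecture}, arXiv:2610.41931.

\bibitem{BW} D.~Burns, J.~Wahl, \emph{Local contributions to global deformations of surfaces}, Invent. Math. \textbf{26} (1974), 67--88.

\bibitem{CDGK} C.~Ciliberto, T.~Dedieu, C.~Galati, A.~L.~Knutsen, \emph{Nonemptiness of Severi varieties on Enriques surfaces}, Forum Math. Sigma \textbf{11} (2023), e52.

\bibitem{CM} C.~Ciliberto, R.~Miranda, \emph{Homogeneous interpolation on ten points}, J. Algebraic Geom. \textbf{20} (2011), 685--726.

\bibitem{CMR} C.~Ciliberto, R.~Miranda, J.~Ro\'e, \emph{Quadric cones on the boundary of the Mori cone for very general blowups of the plane}, arXiv:2310.10507.

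\bibitem{CD} F.~R.~Cossec, I.~V.~Dolgachev, \emph{Enriques surfaces I}, Progr. Math. \textbf{76}, Birkh\"auser, 1989.

\bibitem{DR} C.~Dionne, M.~Roth, \emph{Seshadri constants on $\PP^1\times\PP^1$, and applications to the symplectic packing problem}, arXiv:2406.11656.

\bibitem{DK} I.~Dolgachev, S.~Kond\=o, \emph{Enriques surfaces II}, Springer, 2025.

\bibitem{GK} C.~Galati, A.~L.~Knutsen, \emph{Rational curves and Seshadri constants on Enriques surfaces}, arXiv:2212.08191.

\bibitem{It} A.~Ito, \emph{Seshadri constants via toric degenerations}, J. Reine Angew. Math. \textbf{695} (2014), 151--174.

\bibitem{LU} A.~Laface, L.~Ugaglia, \emph{Irrational Seshadri constants from dihedral orbits}, arXiv:2609.26521.

\bibitem{MMSZ} G.~Malara, \L.~Merta, J.~Szpond, M.~Zieli\'nski, \emph{Dihedral reflections and an infinite series of irrational Seshadri constants}, arXiv:2610.01783.

\bibitem{Na} Y.~Namikawa, \emph{Periods of Enriques surfaces}, Math. Ann. \textbf{270} (1985), 201--222.

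\bibitem{Ni} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR-Izv. \textbf{14} (1980), 103--167.

\bibitem{OAI} OpenAI, \emph{Nagata's conjecture for plane curves}, preprint, September 2026, github.com/openai/math.

\bibitem{Pe} I.~Petrakiev, \emph{Homogeneous interpolation and some continued fractions}, arXiv:1211.6380.

\bibitem{Ro} S.~Rollenske, \emph{Transforming local positivity: from minimal valuations to irrational Seshadri constants}, arXiv:2611.18289.

\bibitem{Si} J.~H.~Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Grad. Texts in Math. \textbf{151}, Springer, 1994.

\bibitem{Sz} T.~Szemberg, \emph{On positivity of line bundles on Enriques surfaces}, Trans. Amer. Math. Soc. \textbf{353} (2001), 4963--4972.

\bibitem{Te} J.~Tevelev, \emph{On OpenAI's proof of the Nagata conjecture}, arXiv:2610.30050.

\end{thebibliography}
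\end{document}
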